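\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ch}{\operatorname{ch}}

\title{Theta divisors and subvarieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a very general principally polarised abelian variety or Jacobian of large dimension, the smooth subvarieties of codimension $r$ generate exactly the group $\Z\theta^r$ in cohomology. For Jacobians this group has index $r!$ among the algebraic classes. The cobordism class of each such subvariety is an integer polynomial in the theta divisors, given by a sum over faces of the permutohedron. Using a sharp reverse Bogomolov inequality, we show that the subvariety is an iterated complete intersection if its canonical class is not too large. The method also proves Hartshorne's conjecture for $X^n\subset\PP^{n+r}$ with $K_X=\mathcal O(k-n-1)$ and $n\geq 4r^3k$.
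\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\Theta)$ be a complex principally polarised abelian variety (ppav) of dimension $g$, and let $\theta\in H^2(A,\Z)$ be the class of $\Theta$. If $\Theta$ is smooth, then $r$ general translates of it meet in a smooth variety $\Theta^n_{r-1}$ of dimension $n=g-r$ and class $\theta^r$. Buchstaber and Veselov \cite{BV1,BV2} computed the cobordism classes of these intersections and found that their Todd genera count the faces of the permutohedron $\Pi^{g-1}$. One of their motivations is the Milnor--Hirzebruch problem of describing the Chern numbers of irreducible algebraic varieties.

We show that in small codimension these examples govern all smooth subvarieties of $A$. Subvarieties are always irreducible. We write $N$ for the normal bundle of $X$, $\cl(X)$ for its cohomology class and $[X]$ for its complex cobordism class.

Call $A$ {\it Hodge-general} if its rational Hodge classes are spanned by the powers of $\theta$. Very general ppav and very general Jacobians have this property \cite[\S\S17.4, 17.5]{BL}. The integral Hodge classes of degree $2r$ are then the multiples of $\theta^r/r!$. Our first result says that a smooth subvariety can use no part of this denominator.

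\begin{Theorem}\label{main}
Let $r\geq2$, and let $A$ be a Hodge-general ppav of dimension
\begin{equation}\label{range}
g\geq 2r(2+\log_2 r).
\end{equation}
For every smooth subvariety $X\subset A$ of codimension $r$ there are integers $e_1,\dots,e_r$ such that
$$
c(N)=1+e_1\theta+\dots+e_r\theta^r,\qquad \cl(X)=e_r\theta^r .
$$
The classes of these subvarieties generate exactly $\Z\theta^r$.
\end{Theorem}

Borel and Haefliger \cite{BH} asked whether algebraic classes are integer combinations of classes of smooth subvarieties. The first counterexamples are due to Hartshorne, Rees and Thomas \cite{HRT}. On a Jacobian, $\theta^r/r!$ is the class of the subvariety $W_{g-r}$. So Theorem \ref{main} gives the complete answer for very general Jacobians in the range (\ref{range}):
$$
\{\text{algebraic classes}\}\big/\langle\text{classes of smooth subvarieties}\rangle\cong\Z/r!.
$$
The case $r=2$ is due to Debarre \cite{D2}. Benoist and Debarre \cite{BD} proved that this quotient has even order if $g\geq4r-2$ and the binary expansion of $r$ satisfies a certain condition, and they studied $r=4$ separately. The variety $W_{g-r}$ is smooth for $g\leq2r+1$, so (\ref{range}) is optimal up to a logarithmic factor.

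The $n$-dimensional faces of $\Pi^{g-1}$ correspond to the ordered partitions $(B_1,\dots,B_r)$ of $\{1,\dots,g\}$ into non-empty blocks. Let $\Theta^m$ denote a smooth theta divisor of dimension $m$.

\begin{Theorem}\label{faces}
In the setting of Theorem \ref{main}, let $\alpha_1,\dots,\alpha_r$ be the roots of $x^r-e_1x^{r-1}+\dots+(-1)^re_r$. Then
\begin{equation}\label{facesum}
[X]=\sum_{(B_1,\dots,B_r)}\ \prod_{i=1}^r\alpha_i^{|B_i|}\,[\Theta^{|B_i|-1}].
\end{equation}
The class $[X]$ lies in the ring $\Z\big[[\Theta^1],[\Theta^2],\dots\big]$, and all Chern numbers of $X$ are divisible by $g!$.
\end{Theorem}

The next result describes $X$ itself. We call $X$ an {\it iterated complete intersection of type $(d_1,\dots,d_r)$} if there is a chain of subvarieties
$$
A=Y_0\supset Y_1\supset\dots\supset Y_r=X
$$
in which $Y_i$ is the zero scheme of a section of $L_i|_{Y_{i-1}}$, where $L_i$ is a line bundle on $A$ with $c_1(L_i)=d_i\theta$. The section need not extend to $A$; a derivative of the theta function on $\Theta$ is an example.

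\begin{Theorem}\label{ci}
In the setting of Theorem \ref{main}, let $K_X\equiv k\theta$ and suppose that $rk<\sqrt n$. Then $X$ is an iterated complete intersection of some type $(d_1,\dots,d_r)$, with $d_i\geq1$ and $\sum d_i=k$.
\end{Theorem}

This is an analogue of the theorem of Barth and Van de Ven \cite{Barth} for projective space. Their argument uses lines, which abelian varieties do not contain. We use instead an upper bound for the discriminant of a globally generated bundle (Theorem \ref{reverse}). A special case is the following restriction on Chern numbers.

\begin{Theorem}\label{ineq}
Let $X$ be a smooth subvariety of dimension $n\geq2$ and codimension $r$ in any abelian variety, with $K_X$ ample. Then
$$
c_2(X)K_X^{n-2}\geq\frac{(r+1)(n-r)}{2r(n-1)}\,K_X^n .
$$
\end{Theorem}

Smooth theta divisors attain equality. For $n\geq r^2$ the bound is stronger than the Miyaoka--Yau inequality, whose constant is $n/(2n+2)$.

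In the last section we turn to Hartshorne's conjecture \cite{H2} that smooth subvarieties of small codimension in projective space are complete intersections.

\begin{Theorem}\label{proj}
Let $X\subset\PP^{n+r}$ be smooth of dimension $n$ and codimension $r\geq2$, with $K_X=\mathcal O_X(k-n-1)$ and $k\geq1$. If $n\geq4r^3k$, then $X$ is a complete intersection.
\end{Theorem}

For $r=2$, bounds of this kind with better constants are due to Ran \cite{Ran} and to Ballico and Chiantini \cite{BC}. In higher codimension, the criteria known to us bound the degree of $X$ at most linearly in $n$, or restrict its equations \cite{Barth,BEL,Fa,IR}. Here nothing is assumed about the equations, and for fixed $r$ the degree may be of order $n^r$.

We do not prove Hartshorne's conjecture for arbitrary $k$ in either setting. We also say nothing about singular subvarieties of a very general ppav, for which see \cite{EGS}.

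\section{Theta divisors, cobordisms and Lefschetz theorems}

We first collect the known results that we need.

By \cite{BV1}, the exponential of the formal group of complex cobordisms is
$$
\beta(z)=\sum_{m\geq1}[\Theta^{m-1}]\frac{z^m}{m!},\qquad[\Theta^0]=1.
$$
If the stable normal bundle of a compact complex manifold $X$ has Chern roots $x_i$, then \cite[\S3]{BV1}
\begin{equation}\label{CD}
[X]=\int_X\prod_i\frac{\beta(x_i)}{x_i}.
\end{equation}

Let $M$ be $\PP^{n+r}$ or a simple abelian variety of dimension $n+r$, and let $X\subset M$ be smooth of dimension $n>r$. Then $N$ is globally generated and ample \cite[\S6.3]{Laz}, and the following hold.

\smallskip
{\bf (L)} {\it We have $\pi_j(M,X)=0$ for $j\leq n-r+1$.} This is the theorem of Barth and Larsen for projective space \cite[Ch.~3]{Laz}, and of Sommese \cite{So} for abelian varieties (see also \cite{D1}). In particular, $\pi_1(X)=\pi_1(M)$ and $H^j(X,\Z)=H^j(M,\Z)$ for $j\leq n-r$. Any map to $M$ from a CW-complex of dimension at most $n-r$ is homotopic to a map into $X$.

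\smallskip
{\bf (C)} {\it If $Z$ is an irreducible complete variety and $f:Z\to M$ has $\dim f(Z)>r$, then $f^{-1}(X)$ is connected.} For projective space this is the Fulton--Hansen theorem \cite[\S3.3]{Laz}. For abelian varieties we may assume $Z$ normal and projective. Debarre \cite[\S2]{D1} shows that $X$ and $Z$ lift along some isogeny $\widetilde M\to M$ so that $X\times_{\widetilde M}Z$ is connected. This isogeny is trivial because $\pi_1(X)=\pi_1(M)$.

\smallskip
A Hodge-general ppav has Picard number one, so it is simple. On it, as on projective space, every subvariety of dimension at least $r$ meets $X$, because the product of their classes is non-zero.

Finally, the Chern character of a complex vector bundle on a real torus is integral, by Bott periodicity and the K\"unneth formula. If $\theta$ is a unimodular symplectic class on $T^{2m}$, then $\theta^j/j!$ is a primitive integral class for $j\leq m$.

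\section{Integrality of Chern classes and faces of permutohedra}

As in \cite{D2,BD}, we combine (L) with integrality of characteristic classes. The new ingredient is the following lemma. Put
$$
\kappa=r(1+\lfloor\log_2r\rfloor).
$$
Condition (\ref{range}) gives $n-r\geq2\kappa\geq4r$.

\begin{Lemma}\label{power}
Let $f\in\Q[x]$ be monic of degree at most $r$. If the power sums $p_1,\dots,p_\kappa$ of its roots are integers, then $f\in\Z[x]$.
\end{Lemma}

\begin{proof}
Suppose that for some prime $p$ exactly $s\geq1$ roots $\alpha_1,\dots,\alpha_s\in\overline{\Q}_p$, counted with multiplicity, have $|\alpha_i|_p>1$. These roots are permuted by the Galois group of $\Q_p$, and the others are integral. Hence
$$
P_j:=\alpha_1^j+\dots+\alpha_s^j\in\Z_p\qquad(0\leq j\leq\kappa),
$$
and $\prod_{i=1}^s(1-x/\alpha_i)=1+a_1x+\dots+a_sx^s$ with all $a_i\in p\Z_p$. Substituting $x=\alpha_i$, multiplying by $\alpha_i^j$ and summing over $i$, we get
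$$
P_j=-(a_1P_{j+1}+\dots+a_sP_{j+s}).
$$
By induction on $t$, $p^t$ divides $P_j$ whenever $0\leq j\leq\kappa-ts$. Take $j=0$ and $t=1+\lfloor\log_2r\rfloor$. Then $p^t$ divides $P_0=s$, which is impossible since $p^t>r\geq s$.
\end{proof}

\begin{prop}\label{integral}
Let $X$ be as in Theorem \ref{main}. If a complex vector bundle $V$ on $X$ of rank at most $r$ has rational Chern classes $c_i(V)=e_i\theta^i$, then all $e_i$ are integers.
\end{prop}

\begin{proof}
Let $T^{2\kappa}\subset A$ be the real subtorus spanned by $\kappa$ pairs of a symplectic basis of $H_1(A,\Z)$. By (L), its inclusion is homotopic to a map into $X$. The pullback of $V$ has $\ch_j=p_j\theta^j/j!$, where $p_j$ are the power sums of the roots of $x^r-e_1x^{r-1}+\dots+(-1)^re_r$. Hence $p_j\in\Z$ for $j\leq\kappa$, and Lemma \ref{power} applies.
\end{proof}

We can now prove Theorem \ref{main}. By (L), each $c_i(N)$ is the restriction of a unique Hodge class on $A$, so $c_i(N)=e_i\theta^i$ with $e_i\in\Q$. By Proposition \ref{integral}, $e_i\in\Z$. The self-intersection formula $\cl(X)|_X=c_r(N)$ and (L) give $\cl(X)=e_r\theta^r$. Conversely, $|2\Theta|$ and $|3\Theta|$ have no base points, so $2^r\theta^r$ and $3^r\theta^r$ are classes of smooth complete intersections. They generate $\Z\theta^r$. \qed

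\smallskip
To prove Theorem \ref{faces}, note that $N$ is the stable normal bundle of $X$ and that $\int_A\theta^g=g!$. Since $\cl(X)=\prod_i(\alpha_i\theta)$, formula (\ref{CD}) becomes
$$
[X]=\int_A\prod_{i=1}^r\beta(\alpha_i\theta)
=\sum_{\substack{m_1+\dots+m_r=g\\ m_i\geq1}}\frac{g!}{m_1!\cdots m_r!}\prod_{i=1}^r\alpha_i^{m_i}[\Theta^{m_i-1}].
$$
This is (\ref{facesum}). The coefficient of each monomial in the theta divisors is a symmetric integer polynomial in the $\alpha_i$, hence an integer. Finally, $c(X)=c(N)^{-1}\in\Z[\theta]$, so every Chern number is a multiple of $\int_X\theta^n=e_r\,g!$. \qed

\smallskip
Since $Td(\Theta^m)=(-1)^m$, we obtain
$$
Td(X)=(-1)^n\sum_{(B_1,\dots,B_r)}\alpha_1^{|B_1|}\cdots\alpha_r^{|B_r|}.
$$
For $\alpha_1=\dots=\alpha_r=1$ this is the face count of \cite[Theorem 1.1]{BV2}.

For a single subvariety, the assumption on Hodge classes can be dropped at the cost of a much larger dimension.

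\begin{Theorem}
For every $r\geq2$ there is $g_1$ with the following property. If $A$ is a simple ppav of dimension $g\geq g_1$ and $X\subset A$ is smooth with $\cl(X)=m\theta^r/r!$, then $r!$ divides $m$.
\end{Theorem}

\begin{proof}
Assume (\ref{range}). Let $\omega_i\in H^{2i}(A,\Z)$ restrict to $c_i(N)$, so that $\omega_r=\cl(X)$. View the $\omega_i$ as alternating forms on $H_1(A,\Z)$, and fix a symplectic basis $u_j,v_j$.

The {\it pattern} of a sequence of basis vectors consists of its letters $u,v$ and the relations $<,=,>$ between its indices. By Ramsey's theorem, for large $g$ there are $3\kappa$ indices on which the values of all $\omega_i$ modulo $\kappa!$ depend only on the pattern. Renumber them $1,\dots,3\kappa$ and put
$$
u'_t=u_{3t-2}-u_{3t-1},\qquad v'_t=v_{3t-2}-v_{3t}\qquad(1\leq t\leq\kappa).
$$
These vectors form a symplectic basis of a subtorus $T^{2\kappa}$.

If exactly one of $u'_t,v'_t$ is among the arguments of $\omega_i$, its two summands give equal patterns with opposite signs, and the value is $0$ modulo $\kappa!$. The residue of $\omega_i(u'_{t_1},v'_{t_1},\dots,u'_{t_i},v'_{t_i})$ does not depend on $t_1<\dots<t_i$. So on $T^{2\kappa}$ we have $\omega_i\equiv m_i\theta^i/i!\pmod{\kappa!}$ for some integers $m_i$, with $m_r=m$.

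Let $p_j$ be the power sums corresponding to $e_i=m_i/i!$. Deform $T^{2\kappa}$ into $X$ and pull back $N$. Since $j!\ch_j$ is an integer polynomial in the Chern classes, $p_j\theta^j$ is an integral class congruent to $j!\ch_j(N)$ modulo $\kappa!$. Hence $p_j\in\Z$ for $j\leq\kappa$, and Lemma \ref{power} gives $m/r!\in\Z$.
\end{proof}

\section{Globally generated bundles and random partitions}

Bogomolov's inequality bounds $\ch_2$ from above in terms of the Harder--Narasimhan slopes. For globally generated bundles there is a matching lower bound, with an error of order $1/n$.

\begin{Theorem}\label{reverse}
Let $X$ be a smooth projective variety of dimension $n\geq2$, and let $E$ be a globally generated bundle of rank $r$ with $H=c_1(E)$ ample. Let $0=E_0\subset\dots\subset E_l=E$ be a filtration with torsion-free quotients $G_j$ of ranks $q_j>0$, such that the numbers
$$
\nu_j=\frac{c_1(G_j)H^{n-1}}{q_jH^n}
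$$
are non-increasing. Then
$$
\frac{2\ch_2(E)H^{n-2}}{H^n}\geq\sum_jq_j\nu_j^2-\frac{r^2-1}{r(n-1)}.
$$
\end{Theorem}

We treat the Schur numbers of $E$ as a probability distribution on partitions. The same computation, with eigenvalues of a density matrix in place of Chern roots, is used in quantum spectrum estimation \cite{OW}.

\begin{Lemma}\label{abel}
Let $\nu_1\geq\dots\geq\nu_l$, and divide real numbers $y_1,\dots,y_r$ into consecutive blocks of sizes $q_1,\dots,q_l$. Suppose that for each $j$ the first $j$ blocks have sum at least $q_1\nu_1+\dots+q_j\nu_j$, with equality for $j=l$. Then $\sum y_i^2\geq\sum q_j\nu_j^2$.
\end{Lemma}

\begin{proof}
In block $j$ we have $y_i^2\geq\nu_j^2+2\nu_j(y_i-\nu_j)$. The sum of the linear terms is non-negative by summation by parts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reverse}]
Let $\pi:F\to X$ be the bundle of complete flags of quotients
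$$
\pi^*E=Q_r\to Q_{r-1}\to\dots\to Q_0=0,
$$
and let $x_i$ be the first Chern class of $\ker(Q_i\to Q_{i-1})$. All partitions $\lambda$ below have at most $r$ rows. Put $\xi_\lambda=\prod_ix_i^{\lambda_i+r-i}$, and let $s_\lambda$ be the Schur polynomial of the Chern roots of $E$. The Gysin formula \cite[Ch.~4]{FP} gives
$$
\pi_*\xi_\lambda=s_\lambda,\qquad\pi_*(x_i\xi_\lambda)=s_{\lambda+i}.
$$
Here $\lambda+i$ is obtained by adding a box to row $i$, and $s_{\lambda+i}=0$ if this is not a partition.

The exponents in $\xi_\lambda$ decrease, so $\xi_\lambda$ is a product of the classes $c_q(Q_q)=x_1\cdots x_q$. These are top Chern classes of globally generated bundles. Cutting by general sections shows that they take effective cycles to effective cycles. In particular, $s_\lambda H^{n-|\lambda|}\geq0$.

Let $E'\subset E$ be a subsheaf of rank $q$. The composition
$$
\pi^*\det E'\to\pi^*\Lambda^qE\to\det Q_q
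$$
is non-zero, so $x_1+\dots+x_q-\pi^*c_1(E')$ is effective. Intersecting with $\xi_\lambda\,\pi^*H^{n-m-1}$, where $m=|\lambda|<n$, we get
\begin{equation}\label{step}
\sum_{i\leq q}s_{\lambda+i}H^{n-m-1}\geq c_1(E')\,s_\lambda H^{n-m-1}.
\end{equation}

Let $f^\lambda$ be the number of standard tableaux of shape $\lambda$. Since $\sum_{|\lambda|=m}f^\lambda s_\lambda=H^m$, the numbers $f^\lambda s_\lambda H^{n-m}/H^n$ form a probability distribution on the partitions of $m$. Write $\mathbb E_m$ for its expectation. Pieri's rule $Hs_\lambda=\sum_is_{\lambda+i}$ and the branching rule $f^\mu=\sum_{\lambda+i=\mu}f^\lambda$ give
$$
(\mathbb E_{m+1}-\mathbb E_m)(\lambda_1+\dots+\lambda_q)
=\sum_{|\lambda|=m}f^\lambda\sum_{i\leq q}\frac{s_{\lambda+i}H^{n-m-1}}{H^n}.
$$
By (\ref{step}), this is at least $c_1(E')H^{n-1}/H^n$. Sum over $0\leq m<n$ and take $E'=E_j$. We see that the numbers $y_i=\mathbb E_n(\lambda_i)/n$ satisfy the hypothesis of Lemma \ref{abel}. With $S=\sum q_j\nu_j^2$, it follows that
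$$
\mathbb E_n\sum_i\lambda_i^2\geq n^2\sum_iy_i^2\geq n^2S.
$$

Frobenius' formula for the character of a transposition \cite[I.7]{Mac} gives
$$
n(n-1)\,\frac{2\ch_2(E)H^{n-2}}{H^n}=\mathbb E_n\sum_i\big(\lambda_i^2-(2i-1)\lambda_i\big).
$$
Chebyshev's sum inequality gives $\sum_i(2i-1)\lambda_i\leq rn$. Therefore
$$
\frac{2\ch_2(E)H^{n-2}}{H^n}\geq\frac{nS-r}{n-1}=S-\frac{r-S}{n-1}.
$$
Finally $S\geq1/r$, because $\sum q_j\nu_j=1$.
\end{proof}

The bound is sharp for every $r$. For the universal quotient bundle on a Grassmannian, with the trivial filtration, only the rectangular partition contributes to $\mathbb E_n$, and equality holds.

Theorem \ref{ineq} is the case $E=N$, $l=1$. Indeed, in an abelian variety $c_1(N)=K_X$ and $2\ch_2(N)=2c_2(X)-K_X^2$.

\section{Application: complete intersections in abelian varieties}

In this section $X\subset M$ is either as in Theorem \ref{main}, or a smooth subvariety of $\PP^{n+r}$ of dimension $n\geq r+4$. Let $h$ be $\theta$ or the hyperplane class respectively. Iterated complete intersections in projective space are defined as before. They are ordinary complete intersections, because sections of $\mathcal O(d)$ extend from a complete intersection of positive dimension.

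Refine the Harder--Narasimhan filtration of $N$ so that its quotients $G_1,\dots,G_l$ are torsion-free and slope-stable, with non-increasing slopes. Let $q_j$ be their ranks. By (L),
$$
c_1(G_j)=a_jh,\qquad2\ch_2(G_j)=b_jh^2 .
$$
Both $a_j$ and $b_j$ are integers, since $c_2(G_j)\in\Z h^2/2$. Bogomolov's inequality says that
$$
\delta_j:=a_j^2/q_j-b_j\geq0 .
$$
A stable reflexive sheaf attaining equality is locally free and has a projectively flat Hermite--Einstein metric, by Bando and Siu \cite[Corollary 3]{BS}.

\begin{prop}\label{flag}
If all $\delta_j$ vanish, then $X$ is an iterated complete intersection with $1\leq d_1\leq\dots\leq d_r$, and every $Y_i$ is smooth along $X$.
\end{prop}

\begin{proof}
{\it Step 1: $N$ is filtered by line bundles.} Let $V_j$ be the double dual of $G_j$. It is stable. If the support of $V_j/G_j$ had a component of codimension two, then $V_j$ would violate Bogomolov's inequality. So this support has codimension at least three, and $V_j$ is locally free and projectively flat.

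In the projective case $X$ is simply connected, so stability forces $V_j$ to have rank one. It extends to $M$ by (L).

In the abelian case $c(V_j)=(1+\mu\theta)^{q_j}$ with $\mu=a_j/q_j$, and Proposition \ref{integral} shows that $\mu\in\Z$. Then $V_j(-\mu\Theta)$ comes from an irreducible unitary representation of the abelian group $\pi_1(X)=\pi_1(A)$. So again $V_j$ is the restriction of a line bundle on $M$.

Removing a closed subset of codimension at least three from $X$ changes neither $H^0$ nor $H^1$ of a vector bundle. Hence the successive extensions of the $V_j$, which form $N$ outside such a subset, extend to $X$, and the resulting bundle is $N$. Dualising, we get subbundles
$$
0=F_0\subset\dots\subset F_r=N^*,\qquad F_i/F_{i-1}=L_i^{-1}|_X,
$$
where $L_i$ is a line bundle on $M$ of class $d_ih$ and $d_1\leq\dots\leq d_r$. As $L_1|_X$ is a quotient of the ample bundle $N$, we have $d_1\geq1$.

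\smallskip
{\it Step 2: a formal equation.} We now lift equations through the infinitesimal neighbourhoods of $X$, in the spirit of Faltings \cite{Fa}. Suppose that for some $i<r$ we have constructed $Y=Y_i$. We assume it is a normal irreducible local complete intersection of codimension $i$, containing $X$ and smooth along $X$, and that the ideal $I$ of $X$ in $Y$ satisfies $I/I^2=N^*/F_i$. This holds for $Y_0=M$.

Put $L=L_{i+1}$. The subbundle $F_{i+1}/F_i$ gives a nowhere vanishing section of $(I/I^2)\otimes L$. For $m\geq2$ the bundle
$$
(I^m/I^{m+1})\otimes L=\operatorname{Sym}^m(N^*/F_i)\otimes L
$$
is filtered by line bundles of class $dh$ with $d\leq(1-m)d_{i+1}<0$. Its $H^1$ vanishes by Kodaira's theorem. So our section lifts to a section $\hat s$ of $L$ on the formal completion of $Y$ along $X$.

\smallskip
{\it Step 3: the equation is algebraic.} The normal bundle of $X$ in $Y$ is an extension of ample line bundles, hence ample. By Hartshorne \cite[\S6]{H1}, applied to a resolution of $Y$, the field of formal rational functions along $X$ is a finite extension of $\mathbb C(Y)$. By (C), the preimage of $X$ in any irreducible variety proper and surjective over $Y$ is connected. This implies that $\mathbb C(Y)$ is algebraically closed in that field \cite[Theorem 9.21]{Bad}. So the two fields coincide.

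Thus $\hat s$ comes from a rational section $s$ of $L|_Y$, and $s$ is regular along $X$ by faithful flatness of completion. A polar divisor of $s$ would have dimension at least $n>r$, so it would meet $X$. Since $Y$ is normal, $s$ is regular everywhere.

Let $Y_{i+1}$ be the zero scheme of $s$. It contains $X$, it is smooth along $X$, and the conormal bundle of $X$ in it is $N^*/F_{i+1}$. Each of its components meets the connected variety $X$, so it is irreducible. Its singular locus misses $X$, and so has dimension less than $r$. Being a local complete intersection, $Y_{i+1}$ is therefore normal. The induction ends with $Y_r=X$.
\end{proof}

To prove Theorem \ref{ci}, apply Theorem \ref{reverse} to $E=N$. Here $H=k\theta$ and $\nu_j=a_j/(kq_j)$, so
$$
\sum_j\delta_j\leq\frac{(r^2-1)k^2}{r(n-1)}<\frac1r ,
$$
because $r^2k^2\leq n-1$. Each $\delta_j$ is a non-negative integer multiple of $1/q_j\geq1/r$. Hence all $\delta_j$ vanish, and Proposition \ref{flag} applies. Adjunction gives $\sum d_i=k$. \qed

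\smallskip
This solves the Milnor--Hirzebruch problem for these subvarieties.

\begin{Corollary}
Let $A$ be a very general ppav satisfying (\ref{range}), and let $rk<\sqrt n$. The cobordism classes of smooth subvarieties of codimension $r$ with $K_X\equiv k\theta$ are exactly the classes (\ref{facesum}) in which $\alpha_1,\dots,\alpha_r$ are positive integers with sum $k$.
\end{Corollary}

\begin{proof}
Necessity follows from Theorems \ref{faces} and \ref{ci}. For existence, intersect general translates of smooth divisors in the systems $|\alpha_i\Theta|$.
\end{proof}

It also shows that the intersections of theta divisors are extremal.

\begin{Corollary}
Let $X$ be a smooth subvariety of codimension $r\geq2$ and dimension $n>4r^4$ in a Hodge-general ppav $A$, with $K_X\equiv k\theta$. Then $k\geq r$, and if $k=r$, then $[X]=[\Theta^n_{r-1}]$. If $A$ is a Jacobian, then $k\geq2r$.
\end{Corollary}

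\begin{proof}
We may assume $k<2r$. Then Theorem \ref{ci} applies and gives the first two claims. Moreover $d_1=1$, so $Y_1$ is a translate of $\Theta$ which is smooth along $X$. Hence $\dim\operatorname{Sing}\Theta<r$. For a Jacobian, however, $\dim\operatorname{Sing}\Theta\geq g-4$.
\end{proof}

\section{Relation with Hartshorne's conjecture in projective space}

We now prove Theorem \ref{proj}. In projective space the integrality conditions are stronger than on a torus, and this is what improves $\sqrt n$ to a linear bound.

The bundle $E=N(-1)$ is globally generated and has $c_1(E)=kh$. By (L), $c_i(E)=e_ih^i$. The non-negativity of Schur classes proved in Section 4 gives $0\leq e_i\leq k^i$. So the roots $\alpha_1,\dots,\alpha_r$ of $x^r-e_1x^{r-1}+\dots+(-1)^re_r$ satisfy $|\alpha_i|<2k$.

\begin{Lemma}
All $\alpha_i$ are integers.
\end{Lemma}

\begin{proof}
Put $t=(r+4)k$ and $m=2t+r$. Since $2m+r\leq(7r+16)k\leq n$, a linear subspace $\PP^m$ can be deformed into $X$. The pullback of $E$ has Chern character
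$$
\sum_ie^{\alpha_ih}=\sum_{j=0}^m\Big(\sum_i\binom{\alpha_i}{j}\Big)(e^h-1)^j .
$$
The classes $(e^h-1)^j$ form a basis of $\ch K(\PP^m)$. This gives the Schwarzenberger conditions: $\sum_iR(\alpha_i)\in\Z$ for every integer-valued polynomial $R$ of degree at most $m$.

As in P\'olya's theory of integer-valued entire functions, consider
$$
P(x)=\binom{x+t}{2t+1}=\frac{x}{(2t+1)!}\prod_{j=1}^t(x^2-j^2).
$$
We have $(2t+1)!\geq4^t\,t!^2$. The product formula for $\sinh$ then gives
$$
|P(\alpha_i)|\leq4^{-t}\,\frac{\sinh\pi|\alpha_i|}{\pi}<4^{5k-t}.
$$
Also $r(2k)^{r-1}\leq4^{k(r-1)}$. So for $0\leq j<r$ the integer $\sum_i\alpha_i^jP(\alpha_i)$ has absolute value less than $1$, and vanishes. The Vandermonde determinant of the distinct roots shows that $P(\alpha_i)=0$ for all $i$.
\end{proof}

Order the roots so that $\alpha_1\geq\dots\geq\alpha_r$.

\begin{Lemma}\label{slope}
If $E'\subset E$ is a subsheaf of rank $q$ with $0<q<r$ and $c_1(E')=ah$, then $a\leq\alpha_1+\dots+\alpha_q$.
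\end{Lemma}

\begin{proof}
The bundle $E(2k)$ is globally generated, and its roots $\gamma_i=\alpha_i+2k$ lie in $(0,4k)$. Put
$$
\rho=\gamma_1+\dots+\gamma_q,\qquad a'=a+2kq,\qquad D=q(r-q).
$$
Let $\pi:G\to X$ be the Grassmann bundle of rank $q$ quotients of $E(2k)$, with Pl\"ucker class $\zeta$. Write $\pi_*\zeta^{m+D}=u_mh^m$. The class $\zeta$ is nef, and $\zeta-a'\pi^*h$ is effective as in Section 4. Hence $u_n\geq a'u_{n-1}$.

The number $u_m$ is a polynomial in the $\gamma_i$, equal to the equivariant integral of $\zeta^{m+D}$ over the Grassmannian. In the Duistermaat--Heckman form \cite{DH} this reads
$$
u_m=\binom{m+D}{D}\int_{Gr(q,r)}\phi^m\omega^D .
$$
Here $\omega$ is the Pl\"ucker K\"ahler form, and $\phi(W)$ is the trace of $\operatorname{diag}(\gamma_i)$ composed with the orthogonal projection onto $W$. Since $0<\phi\leq\rho$, we get
$$
a'\leq\frac{u_n}{u_{n-1}}\leq\frac{n+D}{n}\,\rho<\rho+1,
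$$
because $\rho D<4kq^2(r-q)<n$. Both $a'$ and $\rho$ are integers, so $a'\leq\rho$.
\end{proof}

Twist the filtration of Section 5 by $\mathcal O(-1)$. This does not change the $\delta_j$, and we now let $a_j,b_j$ refer to the quotients of $E$. Lemmas \ref{slope} and \ref{abel}, with $y_i=\alpha_i$ and $\nu_j=a_j/q_j$, give
$$
\sum_j\frac{a_j^2}{q_j}\leq\sum_i\alpha_i^2=\sum_jb_j .
$$
So $\sum\delta_j\leq0$, and all $\delta_j$ vanish. By Proposition \ref{flag}, $X$ is a complete intersection. This proves Theorem \ref{proj}. \qed

\end{document}
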